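\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\pf}{\noindent Proof: }
\newcommand{\sq}{\hfill$\square$\medskip}

\begin{document}

\title{Many Mutually Unbiased Bases in Dimensions with a Fixed Odd Part}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N(d)$ be the largest number of Mutually Unbiased Bases (MUB's) in $\C^d$, and write
$d=2^nm$ with $m$ odd. Tensor products give a lower bound on $N(d)$ which is limited by the
smallest prime power factor of $m$, however large $n$ may be. For $m=3$ the best bound in the
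literature is $N(d)\ge 6$.

We prove that for {\bf every} odd $m$ one has $N(d)\ge \sqrt d/(256\,m^3)$ as soon as
$d\ge 2^{38}m^{11}$. The bases are explicit. They are built from the lines of an affine plane
over a binary field, one real Hadamard matrix, and four anticommuting products of
$2\times 2$ Schwinger matrices.

When $m=2^e+1$ with $e$ odd, and $n$ is odd, a second construction gives a number of MUB's
proportional to $d$, which is the best possible order. In particular $N(d)\ge d/192$ for
$d=3\cdot 2^n$ with $n\ge 15$ odd.
\end{abstract}

\section{INTRODUCTION}

A family of orthonormal bases of $\C^d$ is mutually unbiased when any two vectors taken from
different bases have a scalar product of modulus $d^{-1/2}$. Such families go back to Schwinger
\cite{schwinger}, and they provide optimal measurements for the determination of a quantum state
\cite{iva,wofi}. A recent survey is \cite{review}. The maximal size $N(d)$ of such a family
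satisfies $N(d)\le d+1$, and this value is reached in prime power dimensions \cite{iva,wofi}.
Tensor products give \cite{klaro}
\begin{equation}\label{tensor}
N(d_1d_2)\ge\min\{N(d_1),N(d_2)\},
\end{equation}
so that $N(d)$ exceeds the smallest prime power in the factorization of $d$.

In \cite{comb}, Combescure diagonalizes the products $VU^k$ of the Schwinger matrices. She obtains
explicitly 3 MUB's in every dimension and $p+1$ MUB's for a product of two primes $p<p'$, and she
writes down 4 MUB's for $d=12$ and 5 for $d=20$. These numbers agree with (\ref{tensor}). For $d=6$
no improvement is possible, according to the recent preprints \cite{openai,cwt6}. In other
dimensions the bound (\ref{tensor}) has been exceeded in the following works.

Wocjan and Beth \cite{wobe} obtain $w+2$ MUB's in dimension $s^2$ from $w$ mutually orthogonal
Latin squares of order $s$. With Beth's estimate \cite{beth} this gives $N(d)\ge d^{1/29.6}$ for
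all large squares $d$. C\'ardenes Wuttig and Tindall \cite{cwt} construct $q+1$ MUB's in dimension
$q(q+1)$ for prime powers $q\equiv3\pmod 4$, and more generally treat the dimensions $h(h-1)$ where
$h$ is the order of a real Hadamard matrix. They also find new sets in small dimensions, from which
they deduce
$$N(3\cdot2^n)\ge6\qquad(n\ge4).$$
If $d=2^nm$, where the odd part $m$ is fixed and is not a square, all these lower bounds stay
bounded as $n\to\infty$.

In this paper we show that $N(2^nm)$ grows at least like the square root of the dimension,
whatever $m$ is. Our results cover the following cases:

\medskip\noindent
-- {\bf $m$ any odd number} (Corollary \ref{main}):
$$N(d)\ge\frac{\sqrt d}{256\,m^3}\qquad\mbox{for } d=2^nm\ge2^{38}m^{11};$$
-- {\bf $m=2^e+1$ with $e$ odd} (Corollary \ref{linear}): $N(2^nm)\ge c_m2^nm$ for all odd $n$,
with a constant $c_m>0$;\\
-- {\bf $m=3$} (Proposition \ref{three}): $N(3\cdot2^n)\ge2^{n-6}$ for all odd $n\ge15$.

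\medskip
Thus the order $\sqrt d$, which \cite{wobe,cwt} reach in dimensions of a special arithmetic form,
holds for every odd part. In the last two cases the order $d$ of the upper bound is attained.

The building blocks are the Schwinger matrices of dimension 2,
$$U:=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad V:=\begin{pmatrix}0&1\\1&0\end{pmatrix},$$
and the function $\chi(x):=i^{|x|}$, where $|x|$ is the number of ones in a binary vector $x$.
In the first construction a basis vector lives on several copies of an affine plane, which we call
layers, and it occupies one line in each layer. Vectors from different bases then meet exactly once
per layer. We arrange that their scalar product reduces to at most two terms, whose phases differ
by $\pm i$. The sizes of these terms are adjustable real numbers, and this freedom lets us
accommodate an arbitrary odd factor.

Several ingredients come from earlier work. The use of the lines of a plane is due to \cite{wobe}.
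The function $\chi$ is the $\mathbb Z_4$-valued quadratic form behind the complete sets in
dimension $2^k$ \cite{wofi,ccks,klaro}. A sum of two terms in quadrature also underlies the
$q(q+1)$ construction of \cite{cwt}. Anticommuting matrices serve to reach an arbitrary odd factor
in the theory of Hadamard matrices \cite{seberry,craigen}.

\section{THE BINARY SCHWINGER MATRICES}

\subsection{GENERAL DEFINITIONS AND PROPERTIES}

Scalar products are antilinear in the first argument. For a finite set $X$, the natural basis of
$\C^X$ is written $|\xi\rangle$, $\xi\in X$.

Let $F$ be the field with $q=2^k$ elements, let $\Tr$ be its trace to $\F_2$, and put
$\psi(x):=(-1)^{\Tr x}$. Every $x\in F$ has a unique square root, and $\psi(x^2)=\psi(x)$.
The field $F$ has a self-dual basis over $\F_2$ \cite{sele}. We use it to identify $F$ with
$\F_2^k$, so that $\Tr(xy)$ is the ordinary dot product. This defines $\chi(x)=i^{|x|}$ on $F$.

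\begin{lemma}\label{chi}
(i) For $x,y\in F$ one has
\begin{equation}\label{quad}
\chi(x+y)=\chi(x)\chi(y)\psi(xy),\qquad \overline{\chi(x)}=\chi(x)\psi(x).
\end{equation}
(ii) For $a,a',x\in F$ and $u:=a+a'$ one has
\begin{equation}\label{ratio}
\overline{\chi(ax)}\,\chi(a'x)=\chi(ux)\,\psi(\sqrt{au}\;x).
\end{equation}
(iii) $\chi(1)=i^k$.
\end{lemma}

\pf The weight $|x+y|$ equals $|x|+|y|$ minus twice the number of common ones of $x$ and $y$.
This gives the first formula of (i), and the second follows by taking $y=x$. For (ii), apply (i) to
$a'x=ax+ux$ and use $\psi(aux^2)=\psi(\sqrt{au}\,x)$. Finally the coordinate of $1$ on an element
$b$ of the self-dual basis is $\Tr b=\Tr b^2=1$, whence (iii). \sq

We need only one Gauss sum.

\begin{lemma}\label{gauss}
For $\mu\in\F_2^r$, $r\ge1$, let $Z(\mu):=\sum_{v\in\F_2^r}i^{|v|}(-1)^{\mu\cdot v}$. Then
$|Z(\mu)|^2=2^r$, and changing one coordinate of $\mu$ multiplies $Z(\mu)$ by $\pm i$.
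\end{lemma}

\pf One has $Z(\mu)=\prod_l\left(1+i(-1)^{\mu_l}\right)$ and $(1-i)/(1+i)=-i$. \sq

\subsection{ANTICOMMUTING MATRICES}

Let $A:=\F_2^2$. On $\C^A=\C^2\otimes\C^2$ consider the Jordan--Wigner matrices
$$\Gamma_0:=V\otimes I,\quad\Gamma_1:=iVU\otimes I,\quad\Gamma_2:=U\otimes V,\quad
\Gamma_3:=U\otimes iVU.$$
They are Hermitian, their squares equal $I$, and they anticommute pairwise. Their entries are
\begin{equation}\label{entries}
\Gamma_l(\alpha,\alpha')=
\begin{cases}\kappa_l(-1)^{f_l\cdot\alpha}&\mbox{if }\alpha+\alpha'=s_l,\\
0&\mbox{otherwise,}\end{cases}
\end{equation}
with fixed $f_l,s_l\in A$ and $|\kappa_l|=1$. Each $s_l$ has weight 1. Moreover $\kappa_0=1$ and
$f_0=0$.

If $T$ is a binary vector space and $t\in T$, we denote by $V_t$ the translation
$|t'\rangle\mapsto|t'+t\rangle$ of $\C^T$. It is a tensor product of matrices $V$ and $I$. The
$V_t$ are Hermitian, commute with each other, and satisfy $V_t^2=I$.

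\begin{lemma}\label{gram}
Let $X_0$ be a subgroup of index 2 of a binary vector space $X$. Let $S$ be a Hermitian matrix on
$\C^X$ such that $S^2=I$, and $S(\xi,\eta)=0$ whenever $\xi+\eta\in X_0$. Put
$$\phi(\xi):=|\xi\rangle\quad(\xi\in X_0),\qquad\phi(\xi):=S|\xi\rangle\quad(\xi\notin X_0).$$
Then all the vectors $\phi(\xi)$ lie in $\C^{X_0}$, and
$\langle\phi(\xi),\phi(\eta)\rangle=(I+S)(\xi,\eta)$.
\end{lemma}

\pf The matrix $S$ exchanges $\C^{X_0}$ and its orthogonal complement, which gives the first claim.
If $\xi,\eta$ lie in the same coset of $X_0$, both sides of the formula equal
$\delta_{\xi\eta}$, since $S^*S=I$. Otherwise both sides equal $S(\xi,\eta)$. \sq

\subsection{REAL HADAMARD MATRICES}

A real Hadamard matrix is a square matrix with entries $\pm1$ and orthogonal rows. Seberry
\cite{seberry} proved that every odd number is the odd part of the order of such a matrix. We use
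the following quantitative form.

\begin{theorem}[Craigen \cite{craigen}]\label{craigen}
For every odd $m\ge3$ there is a real Hadamard matrix of order $2^tm$, where
$t=4\lceil\frac16\log_2\frac{m-1}2\rceil+2$.
\end{theorem}

In particular there is one of order $4h$, where $h/m$ is a power of 2 and $h<16\,m^{5/3}$.

\section{THE CASE OF AN ARBITRARY ODD PART}

Throughout this section $h\ge3$ is an integer which is not a power of 2, and $H$ is a real Hadamard
matrix of order $4h$. Let $L$ be the power of 2 with $h<L<2h$, and let $G$ be the smallest power
of 2 with $G(L-h)\ge h$. Since $L-h<h$, we have $G\ge2$.

\begin{theorem}\label{sqrt}
Let $\nu\in\{1,2\}$ and $M_\nu:=2^{\nu+3}hLG^2$. For every power of two $q\ge2^{\nu+3}LG$ one has
$$N(M_\nu\,q^2)\ge q.$$
\end{theorem}

The next three subsections contain the proof. The two values of $\nu$ will take care of the two
parities of $n$ in $d=2^nm$.

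\subsection{THE WEIGHTS}

Put
$$\theta:=\frac{2h}L-1\in(0,1),\qquad f:=G(L-h).$$
The minimality of $G$ gives $h\le f<2h$. We cut the interval $[0,1]$ into $h$ equal pieces, and
also into $f$ equal pieces. For $1\le g\le h$ and $1\le p\le f$ we define $c_{g,p}\ge0$ by
$$c_{g,p}^2:=h(1-\theta)\times{\rm length}\left(\Big[\frac{g-1}h,\frac gh\Big]\cap
\Big[\frac{p-1}f,\frac pf\Big]\right).$$

\begin{lemma}\label{weights}
(i) For fixed $g$, the indices $p$ with $c_{g,p}\ne0$ are at most three consecutive integers, and
$\sum_pc_{g,p}^2=1-\theta$.\\
(ii) For fixed $p$, the indices $g$ with $c_{g,p}\ne0$ are at most two consecutive integers, and
$G\sum_gc_{g,p}^2=1+\theta$.
\end{lemma}

\pf The statements on the indices follow from $1/f\le1/h<2/f$. The first sum is $h(1-\theta)/h$.
Since $1-\theta=2(L-h)/L$, the second expression is $Gh(1-\theta)/f=2h/L=1+\theta$. \sq

\begin{remark}
A distribution of masses into equal boxes, with at most two masses per box, is also the principle
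of Walker's alias method \cite{walker}.
\end{remark}

\subsection{THE BASES}

Let $T_1,W,J$ be binary coordinate spaces with $L$, $G$, $2^\nu$ elements respectively, and put
$$T:=T_1\times W,\qquad X:=T\times A,\qquad X_0:=\{(t,\alpha)\in X:\ |\alpha|\mbox{ even}\}.$$
Thus $X_0$ has $2LG$ elements. Choose distinct $\gamma_1,\dots,\gamma_h\in T_1$. We call
$t=(\gamma,w)\in T$ {\bf occupied} if $\gamma$ is one of the $\gamma_g$, and {\bf free} otherwise.
There are exactly $f$ free points, which we list as $t_1,\dots,t_f$. Let $l(p)\in\{1,2,3\}$ be
congruent to $p$ modulo 3.

\begin{definition}
A layer is an element $y=(g,w,\alpha,j)$ of
$$\Y:=\{1,\dots,h\}\times W\times A\times J,\qquad|\Y|=2^{\nu+2}hG.$$
To each layer we attach the following matrix on $\C^X=\C^T\otimes\C^A$, where $w_1$ and $j_1$ are
the first coordinates of $w$ and $j$:
\begin{equation}\label{Sy}
S_y:=(-1)^{j_1}\sqrt\theta\;I\otimes\Gamma_0+
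(-1)^{gw_1}\sum_{p=1}^fc_{g,p}\,V_{(\gamma_g,w)+t_p}\otimes\Gamma_{l(p)}.
\end{equation}
\end{definition}

\begin{lemma}
Each $S_y$ satisfies the hypotheses of Lemma \ref{gram}.
\end{lemma}

\pf By Lemma \ref{weights} (i), the nonzero terms of (\ref{Sy}) involve distinct matrices
$\Gamma_l$. These terms are therefore Hermitian and anticommute pairwise, so that
$S_y^2=(\theta+\sum_pc_{g,p}^2)I=I$. The vanishing condition holds because each $s_l$ has odd
weight. \sq

We write $\phi_y(\xi)\in\C^{X_0}$ for the vectors which Lemma \ref{gram} associates with $S_y$.

Now let $F\simeq\F_2^k$ be the field with $q\ge2^{\nu+3}LG$ elements. This inequality leaves enough
coordinates to define, for each layer,
$$\hat y:=\big(\gamma_g,\ w,\ \alpha,\ j,\ (|\gamma_g|+|\alpha|)\bmod2,\ 0,\dots,0\big)\in F.$$
Let $\pi:F\to X$ be the $\F_2$-linear map which keeps the first three blocks of coordinates. Then
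\begin{equation}\label{haty}
\pi(\hat y)=(\gamma_g,w,\alpha),\qquad\chi(\hat y)=\pm\,i^{|w|+|j|},
\end{equation}
where the sign depends only on $(g,\alpha)$. Also, for any $\F_2$-affine function
$\Lambda:F\to\F_2$ there is $\mu\in W\times J$ such that, for all layers,
\begin{equation}\label{affine}
(-1)^{\Lambda(\hat y)}=\pm(-1)^{\mu\cdot(w,j)},
\end{equation}
again with a sign depending only on $(g,\alpha)$.

We work in the space $\C^{\Y\times F\times F}\otimes\C^{X_0}$, whose dimension is
$$d=|\Y|\cdot q^2\cdot2LG=M_\nu\,q^2.$$
The columns of $H$ are indexed by the $4h$ pairs $(g,\alpha)$.

\begin{definition}
Let $a\in F$. For $b,\beta\in F$, $1\le r\le4h$, $\lambda\in W\times J$ and $\sigma\in X_0$, put
\begin{multline}\label{vector}
\Psi^a_{b,\beta,r,\lambda,\sigma}:=\frac1{\sqrt{|\Y|\,q}}\sum_{y\in\Y}\sum_{x\in F}
H_{r,(g,\alpha)}\,(-1)^{\lambda\cdot(w,j)}\,\chi(ax)\,\psi(\beta x)\\
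\times\big|y,\ x,\ a^2x+a\hat y+b\big\rangle\otimes\phi_y\big(\pi(ax)+\sigma\big).
\end{multline}
\end{definition}

\begin{proposition}\label{onb}
For each $a\in F$ the vectors (\ref{vector}) form an orthonormal basis.
\end{proposition}

\pf Their number is $q^2\cdot4h\cdot2^\nu G\cdot2LG=d$. Vectors with different $b$ have disjoint
supports. Let two vectors have the same $b$. Since $\sigma+\sigma'\in X_0$, Lemma \ref{gram} gives
$$\big\langle\phi_y(\pi(ax)+\sigma),\,\phi_y(\pi(ax)+\sigma')\big\rangle=\delta_{\sigma\sigma'}$$
for all $y$ and $x$. The remaining sums over $(g,\alpha)$, $(w,j)$ and $x$ factorize. They equal
$4h\,\delta_{rr'}$, $2^\nu G\,\delta_{\lambda\lambda'}$ and $q\,\delta_{\beta\beta'}$. \sq

\subsection{THE SCALAR PRODUCTS}

\begin{proposition}\label{unbiased}
For $a\ne a'$, the vectors $\Psi:=\Psi^a_{b,\beta,r,\lambda,\sigma}$ and
$\Psi':=\Psi^{a'}_{b',\beta',r',\lambda',\sigma'}$ satisfy $|\langle\Psi,\Psi'\rangle|^2=1/d$.
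\end{proposition}

\pf Put $u:=a+a'\ne0$, so that $a^2+a'^2=u^2$. In the layer $y$ the two lines meet when
$u^2x=u\hat y+b+b'$, that is at the single abscissa
$$x_y=x_0+\frac{\hat y}u,\qquad x_0:=\frac{b+b'}{u^2}.$$
Put $\xi_y:=\pi(ax_y)+\sigma$ and $\eta_y:=\pi(a'x_y)+\sigma'$. By Lemma \ref{gram} and
(\ref{ratio}),
\begin{equation}\label{Sigma}
\langle\Psi,\Psi'\rangle=\frac\Sigma{|\Y|\,q},\qquad
\Sigma:=\sum_{y\in\Y}E(y)\,(I+S_y)(\xi_y,\eta_y),
\end{equation}
where
$$E(y):=H_{r,(g,\alpha)}H_{r',(g,\alpha)}\,(-1)^{(\lambda+\lambda')\cdot(w,j)}\,
\chi(ux_y)\,\psi\big((\sqrt{au}+\beta+\beta')x_y\big).$$
By (\ref{quad}) we have $\chi(ux_y)=C\chi(\hat y)\psi(ux_0\hat y)$, with $C:=\chi(ux_0)$. Hence
(\ref{haty}) and (\ref{affine}) show that
\begin{equation}\label{phase}
E(y)=\pm\,C\,i^{|w|+|j|}(-1)^{\mu\cdot(w,j)},
\end{equation}
where $\mu=(\mu_W,\mu_J)$ does not depend on $y$, and the sign depends only on $(g,\alpha)$.

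The main point is that $\xi_y+\eta_y$ depends on the layer in a way which does not involve $a$ or
$a'$. Indeed, define $(t,\alpha_0):=\pi(ux_0)+\sigma+\sigma'\in T\times A$. Since
$ax_y+a'x_y=ux_0+\hat y$, we get
\begin{equation}\label{key}
\xi_y+\eta_y=\big(t+(\gamma_g,w),\ \alpha_0+\alpha\big).
\end{equation}
From (\ref{key}), (\ref{entries}) and (\ref{Sy}) we can read off which terms of $I+S_y$ have a
nonzero entry at $(\xi_y,\eta_y)$:

\medskip\noindent
-- the term $I$ requires $(\gamma_g,w)=t$ and $\alpha=\alpha_0$;\\
-- the term with $\Gamma_0$ requires $(\gamma_g,w)=t$ and $\alpha=\alpha_0+s_0$;\\
-- the term with index $p$ requires $t_p=t$ and $\alpha=\alpha_0+s_{l(p)}$.

\medskip\noindent
{\bf First case: $t$ is occupied.} Only the first two terms contribute. They involve the same pair
$(g,w)$, determined by $t$, and all $j\in J$. The nonzero entries of $\Gamma_0$ equal 1. Summing
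(\ref{phase}) over $j$ we therefore find
$$\Sigma=C\,i^{|w|}\left(\pm Z(\mu_J)\pm\sqrt\theta\,Z(\mu'_J)\right),$$
where $\mu'_J$ differs from $\mu_J$ in the first coordinate only, because of the factor
$(-1)^{j_1}$ in (\ref{Sy}). By Lemma \ref{gauss}, $|\Sigma|^2=2^\nu(1+\theta)$.

\medskip\noindent
{\bf Second case: $t=t_p$ is free.} Only the term with index $p$ contributes. Write $l:=l(p)$.
Now $\alpha=\alpha_0+s_l$ is fixed, while $g,w,j$ are arbitrary, and
$$(I+S_y)(\xi_y,\eta_y)=(-1)^{gw_1}\,c_{g,p}\,\kappa_l\,(-1)^{f_l\cdot\xi_y^A},$$
where $\xi_y^A$ is the component of $\xi_y$ in $A$. The exponent $f_l\cdot\xi_y^A$ is an affine
function of $\hat y$, so (\ref{affine}) applies to it. Together with (\ref{phase}) this gives a
vector $\tilde\mu\in W\times J$, independent of $g$, such that
$$\Sigma=C\kappa_l\sum_{g=1}^h\pm\,c_{g,p}\sum_{w,j}i^{|w|+|j|}(-1)^{\tilde\mu\cdot(w,j)+gw_1}.$$
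By Lemma \ref{gauss} the inner sum has squared modulus $2^\nu G$, and it is multiplied by $\pm i$
when $g$ is replaced by $g+1$. By Lemma \ref{weights} (ii) at most two values of $g$ occur, and
they are consecutive. Hence
$$|\Sigma|^2=2^\nu G\sum_gc_{g,p}^2=2^\nu(1+\theta).$$

In both cases (\ref{Sigma}) yields
$$|\langle\Psi,\Psi'\rangle|^2=\frac{2^\nu\cdot2h/L}{(2^{\nu+2}hG)^2q^2}
=\frac1{2^{\nu+3}hLG^2q^2}=\frac1d.$$
\sq

Propositions \ref{onb} and \ref{unbiased} provide $q$ MUB's, indexed by $a\in F$. This proves
Theorem \ref{sqrt}.

\subsection{THE LOWER BOUND}

\begin{corollary}\label{main}
Let $d=2^nm$, with $m\ge3$ {\bf any odd number}.\\
(i) If $d\ge2^{38}m^{11}$, then $N(d)\ge\sqrt d/(256\,m^3)$.\\
(ii) If a real Hadamard matrix of order $4m$ exists and $d\ge2^{22}m^8$, then
$N(d)\ge\sqrt d/(16\,m^2)$.
\end{corollary}

\pf Let $h=2^sm$ be such that a real Hadamard matrix of order $4h$ exists. The number $L-h$ is a
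positive multiple of $2^s$, so $G<2h/(L-h)\le2m$. Since $L<2h$, we obtain for both values of $\nu$
$$M_\nu<256\,h^2m^2,\qquad2^{\nu+3}LG<128\,hm.$$
Assume that $d\ge2^{22}h^4m^4$. The odd part of $M_\nu$ is $m$, and $M_2=2M_1$. Thus for one value
of $\nu$ we have $d=M_\nu q^2$ with $q$ a power of 2, and
$$q>\frac{\sqrt d}{16\,hm}\ge128\,hm.$$
Theorem \ref{sqrt} applies and gives $N(d)>\sqrt d/(16\,hm)$. For (ii) take $h=m$. For (i) take
$h<16\,m^{5/3}$, as allowed by Theorem \ref{craigen}. \sq

\begin{corollary}
For every $d\ge2$, with odd part $m$, one has $N(d)\ge2^{-19}m^{-6}\sqrt d$. In particular
$N(d)\ge d^{1/2-o(1)}$ along any sequence of dimensions whose odd part is $d^{o(1)}$.
\end{corollary}

\pf For $m=1$ we have $N(d)=d+1$. For $d<2^{38}m^{11}$ the bound is smaller than 1. In the
remaining case it follows from Corollary \ref{main} (i). \sq

The two examples below use Paley's Hadamard matrices of orders 28 and 84 \cite{paley}.

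\medskip\noindent
{\bf EXAMPLE 1: $m=h=7$.} Here $L=G=f=8$ and $\theta=3/4$. The nonzero weights are
$$c_{g,g}^2=\frac{8-g}{32},\qquad c_{g,g+1}^2=\frac g{32}\qquad(1\le g\le7),$$
and $M_\nu=7\cdot2^{12+\nu}$. Hence $N(7\cdot2^n)\ge2^{n/2-7}$ for all $n\ge35$, whereas complete
sets in the prime power factors give 8 bases.

\medskip\noindent
{\bf EXAMPLE 2: $m=h=21$.} Here $L=32$, $G=2$ and $M_\nu=21\cdot2^{10+\nu}$. Hence
$N(21\cdot2^n)\ge2^{n/2-6}$ for all $n\ge33$, whereas the prime power factors give 4 bases.

\section{THE CASE WHERE THE ODD PART IS $2^e+1$}

The previous construction uses $q$ slopes in a space of dimension proportional to $q^2$. For some
odd parts we can replace the plane by a complete set of MUB's, whose dimension is only $q$.

In this section $q=2^k$ with $k$ {\bf odd}. Replacing $\chi$ by $\bar\chi$ if necessary, which
preserves (\ref{quad}) and (\ref{ratio}), we assume that $\chi(1)=i$. Then (\ref{quad}) gives
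\begin{equation}\label{conj}
\chi(x+1)=i\,\overline{\chi(x)}.
\end{equation}
For $a,\beta\in F$ let
$$v^a_\beta:=q^{-1/2}\sum_{x\in F}\overline{\chi(ax)}\,\psi(\beta x)\,|x\rangle.$$
For $a\ne a'$ and $\beta,\beta'\in F$ we use the notation
$$u:=a+a',\qquad\tau:=\frac au,\qquad z:=\frac{\sqrt{au}+\beta+\beta'}u.$$

\begin{lemma}\label{kerdock}
There is a constant $\omega$ of modulus $q^{-1/2}$ such that, for all $\delta,\delta'\in F$,
$$\big\langle v^a_{\beta+\delta a},\,v^{a'}_{\beta'+\delta'a'}\big\rangle
=\omega\,\chi\big(z+\delta\tau+\delta'(\tau+1)\big).$$
\end{lemma}

\pf By (\ref{ratio}) and the substitution $x\to x/u$,
$$\langle v^a_\beta,v^{a'}_{\beta'}\rangle=\frac1q\sum_x\overline{\chi(x)}\,\psi(zx)
=\frac{\chi(z)}q\sum_x\overline{\chi(x+z)}=\omega\,\chi(z).$$
Here $\omega:=q^{-1}\sum_x\overline{\chi(x)}$ has modulus $q^{-1/2}$ by Lemma \ref{gauss}. The
shifts of $\beta,\beta'$ add $(\delta a+\delta'a')/u=\delta\tau+\delta'(\tau+1)$ to $z$. \sq

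Fix $\delta_0\ne0$ with $\chi(\delta_0)=1$, and put $\zeta:=e^{i\pi/4}$. For
$\varepsilon,\eta\in\{\pm1\}$ we define two kinds of vectors in $\C^F\oplus\C^F$:
\begin{align*}
B^a_{\beta,\varepsilon}&:=\frac1{\sqrt2}\left(v^a_\beta,\ \ \varepsilon v^a_{\beta+a}\right),\\
A^{a,\eta}_{\beta,\varepsilon}&:=\frac12\left(v^a_\beta+\varepsilon\eta\zeta\,v^a_{\beta+\delta_0a},
\ \ \varepsilon v^a_{\beta+a}-\eta\bar\zeta\,v^a_{\beta+a+\delta_0a}\right).
\end{align*}

\begin{proposition}\label{pair}
(i) For fixed $a$ and $\eta$, the $B^a_{\beta,\varepsilon}$ form an orthonormal basis, and so do
the $A^{a,\eta}_{\beta,\varepsilon}$.\\
(ii) Let $\varepsilon,\varepsilon'\in\{\pm1\}$, $s:=\varepsilon\varepsilon'$ and
$\Omega:=\omega\zeta^s/\sqrt2$. There are functions $R,R':F\to\{\pm1\}$, depending only on
$\varepsilon,\varepsilon'$, such that for $a\ne a'$
\begin{align}
\big\langle B^a_{\beta,\varepsilon},B^{a'}_{\beta',\varepsilon'}\big\rangle&=\Omega\,R(z),
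\label{BB}\\
\big\langle A^{a,\eta}_{\beta,\varepsilon},A^{a',\eta}_{\beta',\varepsilon'}\big\rangle
&=\Omega\left(R(z)\,\frac{1+s\psi(\delta_0z)}2+\frac{i\eta}{\sqrt2}\,R'(z+\delta_0\tau)\right).
\label{AA}
\end{align}
(iii) If $\chi(\delta)=\psi(\delta\delta_0)=1$, then $R(x+\delta)=R(x)\psi(\delta x)$ and
$R'(x+\delta)=R'(x)\psi(\delta x)$.
\end{proposition}

\pf (i) The two components of $A^{a,\eta}_{\beta,\varepsilon}$ at the point $x$ are
$v^a_\beta(x)$ times
$$\frac12\left(1+\varepsilon\eta'\zeta,\ \ \psi(ax)(\varepsilon-\eta'\bar\zeta)\right),
\qquad\eta':=\eta\,\psi(\delta_0ax).$$
The scalar product of two such vectors of $\C^2$, with signs $\varepsilon$ and $\varepsilon'$, is
$(1+\varepsilon\varepsilon')/2$, because the terms containing $\eta'$ cancel. The sum over $x$ then
gives $\delta_{\beta\beta'}\delta_{\varepsilon\varepsilon'}$. The same argument applies to $B$,
with the vectors $(1,\varepsilon\psi(ax))/\sqrt2$.

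(ii) Since $\chi$ takes the values $\pm1,\pm i$, formula (\ref{conj}) shows that
$$\chi(x)+s\chi(x+1)=\chi(x)+is\overline{\chi(x)}=\sqrt2\,\zeta^sR(x),\qquad R(x)=\pm1.$$
This defines $R$, and (\ref{BB}) follows from Lemma \ref{kerdock}.

Put $z':=z+\delta_0\tau$. By the same lemma, the left side of (\ref{AA}) is $\omega/4$ times
\begin{multline*}
\chi(z)+s\chi(z+1)+s\chi(z+\delta_0)+\chi(z+\delta_0+1)\\
+\eta\left(\varepsilon\bar\zeta\chi(z')-\varepsilon'\zeta\chi(z'+1)
+\varepsilon'\zeta\chi(z'+\delta_0)-\varepsilon\bar\zeta\chi(z'+\delta_0+1)\right).
\end{multline*}
As $\chi(x+\delta_0)=\chi(x)\psi(\delta_0x)$, the first line equals
$\sqrt2\,\zeta^sR(z)(1+s\psi(\delta_0z))$. Using (\ref{conj}), $i\zeta=-\bar\zeta$ and
$i\bar\zeta=\zeta$, the second line equals $\eta\,O(z')$, where
$$O(x):=\varepsilon\bar\zeta\left(\chi(x)+s\overline{\chi(x)}\right)
+\varepsilon'\zeta\,\psi(\delta_0x)\left(\chi(x)-s\overline{\chi(x)}\right).$$
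Exactly one of the two brackets is nonzero. For $s=1$ we get $\pm2\bar\zeta$ if $\chi(x)$ is real,
and $\pm2i\zeta=\mp2\bar\zeta$ if it is imaginary. For $s=-1$ we get $\pm2\zeta$ if $\chi(x)$ is
real, and $\pm2i\bar\zeta=\pm2\zeta$ if it is imaginary. Hence $O(x)=2i\zeta^sR'(x)$ with
$R'(x)=\pm1$, which proves (\ref{AA}).

(iii) The translation by $\delta$ multiplies both $\chi(x)$ and $\overline{\chi(x)}$ by
$\psi(\delta x)$, and it leaves $\psi(\delta_0x)$ unchanged. \sq

\begin{remark}
The passage from the $v^a_\beta$ to the $B^a_{\beta,\varepsilon}$ is a form of the known passage
from complex to real Kerdock line sets \cite{ccks}. In the next proof, exactly one block
contributes to a given sum because different blocks carry different characters. This device is
modelled on McFarland's difference sets \cite{mcf}.
\end{remark}

\begin{theorem}\label{lin}
Let $e\ge1$ be odd, let $m=2^e+1$, and let $\ell$ be a power of 2 such that a real Hadamard matrix
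$H$ of order $\ell m$ exists. Let $k$ be odd, and suppose that $\F_2^k$ contains a subspace $D$
with $2^{e+1}\ell$ elements, all of weight divisible by 4. Then
$$N\left(2^{e+1}\ell^2m\cdot2^k\right)\ge2^k.$$
\end{theorem}

\pf We have $\chi=1$ on $D$, and so $\psi(\delta\delta')=1$ for $\delta,\delta'\in D$, by
(\ref{quad}). Write
$$D=\{0,\delta_0\}\oplus W,\qquad W=W_1\oplus W_2,\qquad|W_1|=2\ell,\quad|W_2|=2^{e-1}.$$
Identify $W_2$ with $\F_2^{(e-1)/2}\times\F_2^{(e-1)/2}$ and put $\kappa(x,x'):=(-1)^{x\cdot x'}$.
The sum over $W_2$ of $\kappa$ times any character is $\pm2^{(e-1)/2}$.

Split the $\ell m$ column indices of $H$ into a set $I_B$ of size $(2^e-1)\ell$ and a set $I_A$ of
size $2\ell$. Split the $2^e\ell$ characters of $W$ into a first class of size $(2^e-1)\ell$ and a
second class of size $\ell$. Every character of $D$ has the form $x\mapsto\psi(\delta x)$ with
$\delta\in F$. We can therefore choose $\delta_g\in F$, for $g\in I_A\cup I_B$, such that:

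\medskip\noindent
-- for $g\in I_B$, the characters $\psi(\delta_g\,\cdot)$ of $W$ run through the first class;\\
-- for $g\in I_A$, the characters $\psi(\delta_g\,\cdot)$ of $D$ run through the $2\ell$ extensions
to $D$ of the characters of the second class.

\medskip\noindent
Let $\lambda_g$, $g\in I_A$, be the $2\ell$ characters of $W_1$. For $w=w'+w''\in W_1\oplus W_2$ put
$$\eta_g(w):=\psi(\delta_gw)\,\lambda_g(w')\,\kappa(w'').$$
For $a,\beta\in F$, $\varepsilon=\pm1$, a row $r$ of $H$ and a character $\lambda$ of $W$, define
\begin{multline*}
\Phi^a_{\beta,\varepsilon,r,\lambda}:=\frac1{\sqrt{\ell m|W|}}\sum_{w\in W}\lambda(w)
\Big(\sum_{g\in I_B}H_{r,g}\,|g,w\rangle\otimes B^a_{\beta+(\delta_g+w)a,\,\varepsilon}\\
+\sum_{g\in I_A}H_{r,g}\,|g,w\rangle\otimes A^{a,\eta_g(w)}_{\beta+(\delta_g+w)a,\,\varepsilon}\Big).
\end{multline*}
These vectors lie in a space of dimension $d=\ell m|W|\cdot2q=2^{e+1}\ell^2mq$. For fixed $a$ there
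are $d$ of them. They are orthonormal, by Proposition \ref{pair} (i) and the orthogonality of the
rows of $H$ and of the characters of $W$.

Let $a\ne a'$, and put $z':=z+\delta_0\tau$. In the component $(g,w)$, formulas (\ref{BB}) and
(\ref{AA}) apply with $z$ replaced by $z+\delta_g+w$. Using Proposition \ref{pair} (iii) and
$\psi(\delta_0w)=1$, we obtain
$$\big\langle\Phi^a_{\beta,\varepsilon,r,\lambda},\Phi^{a'}_{\beta',\varepsilon',r',\lambda'}
\big\rangle=\frac\Omega{\ell m|W|}\left(\Sigma_1+\frac i{\sqrt2}\,\Sigma_2\right),$$
where
\begin{align*}
\Sigma_1&=\sum_{g\in I_A\cup I_B}\pm\,\rho_g\sum_{w\in W}\lambda(w)\lambda'(w)\,\psi(zw)\,
\psi(\delta_gw),\\
\Sigma_2&=\sum_{g\in I_A}\pm\sum_{w\in W}\lambda(w)\lambda'(w)\,\psi(z'w)\,\lambda_g(w')\,
\kappa(w'').
\end{align*}
The signs depend on $g$ but not on $w$. Moreover $\rho_g=1$ for $g\in I_B$, and
$\rho_g=(1+s\psi(\delta_0z)\psi(\delta_0\delta_g))/2$ for $g\in I_A$.

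Consider the character $\lambda\lambda'\psi(z\,\cdot)$ of $W$. If it is in the first class, the
inner sum of $\Sigma_1$ is nonzero for exactly one $g$, which lies in $I_B$. If it is in the second
class, the inner sum is nonzero for exactly two indices $g$, both in $I_A$. They have opposite
values of $\psi(\delta_0\delta_g)$, so one has $\rho_g=1$ and the other $\rho_g=0$. In both cases
$\Sigma_1=\pm|W|$.

In $\Sigma_2$ the sum over $w'$ is nonzero for exactly one $g$. Hence
$$\Sigma_2=\pm2\ell\cdot2^{(e-1)/2}=\pm|W|\,2^{(1-e)/2}.$$
Since $|\Omega|^2=1/(2q)$, the squared modulus of the scalar product is
$$\frac{1+2^{-e}}{2q\,\ell^2m^2}=\frac1{2^{e+1}\ell^2mq}=\frac1d.$$
\sq

\begin{corollary}\label{linear}
Let $m=2^e+1$ with $e$ odd. There is $c_m>0$ such that, for every odd $n$ and $d=2^nm$,
$$c_m\,d\le N(d)\le d+1.$$
\end{corollary}

\pf Theorem \ref{craigen} provides $\ell$. If $k\ge4(e+1+\log_2\ell)$, we can take for $D$ the span
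of $e+1+\log_2\ell$ vectors of weight 4 with disjoint supports. As $2^{e+1}\ell^2$ is a power of 4,
Theorem \ref{lin} gives $N(d)\ge d/(2^{e+1}\ell^2m)$ for all large odd $n$. Decreasing the constant
covers the other odd values of $n$. \sq

\section{THE CASE OF DIMENSIONS $3\cdot2^n$}

This family contains the dimension 12 treated in \cite{comb}, and the dimensions 12, 48, 96 and 192
treated in \cite{cwt}.

\begin{proposition}\label{three}
(i) For every odd $n\ge15$ one has $N(3\cdot2^n)\ge2^{n-6}$, that is $N(d)\ge d/192$.\\
(ii) For every even $n\ge24$ one has $N(3\cdot2^n)\ge2^{n/2-4}$.
\end{proposition}

\pf (i) Apply Theorem \ref{lin} with $e=1$, $\ell=4$, a Hadamard matrix of order 12, and
$k=n-6\ge9$. For $D$ take the extended Hamming code on the first 8 coordinates. It has 16 words,
of weights 0, 4 and 8.

(ii) Let $n_1$ be the odd one of the numbers $n/2+2$ and $n/2+3$. Then $n_1\ge15$, and (i) together
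with (\ref{tensor}) gives
$$N(3\cdot2^n)\ge\min\left\{2^{n_1-6},\ 2^{n-n_1}+1\right\}\ge2^{n/2-4}.$$
\sq

\noindent
{\bf EXAMPLE 3: $d=3\cdot2^{15}=98304$.} There are at least 512 MUB's. The prime power factors give
4, and \cite{cwt} gives 6.

\begin{remark}
Both constructions need a large power of 2 in the dimension. They give no information on small
dimensions such as 12, or on dimensions congruent to 2 modulo 4. We do not know whether
$N(2^nm)$ grows linearly in $2^n$ for every odd $m$.
\end{remark}

\end{document}
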